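# Chen's theorem and matrices of large determinant

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an even integer $N$, let $D_{1,2}(N)$ count the primes $p\le N$ such that $N-p$ has at most two prime factors. We prove that $D_{1,2}(N)\ge 2.7\,C_NN/(\log N)^2$ for all large $N$, where $C_N$ is the usual singular product.

## § 1. Introduction

Throughout, $p$ is a prime, $N$ is a large even integer, and $\Omega(n)$ counts the prime factors of $n$ with multiplicity. Put
$$C_N:=\prod_{p\mid N,\,p>2}\frac{p-1}{p-2}\prod_{p>2}\Big(1-\frac1{(p-1)^2}\Big),\qquad \Theta(N):=\frac{C_NN}{(\log N)^2}.$$
Hardy & Littlewood predicted that $N-p$ is prime for $\{2+o(1)\}\Theta(N)$ primes $p$. As an approximation to this conjecture one studies
$$D_{1,2}(N):=|\{p\le N:\Omega(N-p)\le2\}|.$$
Chen [4] proved that $D_{1,2}(N)\ge0.67\,\Theta(N)$. After work of Halberstam & Richert, Chen, Cai & Lu, Wu and Cai, the constant was raised to

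- 0.899 by Wu [22],
- 1.733, and then 1.9728, by R. Li [17],
- 2.0598 by Guo, Li, Luo, Shen & Yan ([11], Proposition 2.2).

We prove the following.

**Theorem.** *Every sufficiently large even integer $N$ satisfies*
$$D_{1,2}(N)\ge 2.7\,\Theta(N).$$

**Corollary.** *Every sufficiently large even integer is of the form $p+rq$, where $p,q$ are primes, $r$ is $1$ or a prime, and $r\le q^{2/3}$.*

Li & Liu [16] obtained the Corollary with the exponent $0.9$, and [11] has $0.699998$.

The results of [17] and [11] rest on the work of Lichtman [18]. For the residue class $N$ and well-factored moduli he reaches the level $N^{153/256}$. In those applications the level drops to $N^{1/2}$ once the modulus has a prime factor above $N^{57/224}$. For a fixed residue class, Pascadi [20] reached $N^{5/8}$, following Bombieri, Friedlander & Iwaniec [3] and Maynard [19]. Our proof has three ingredients.

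(a) In the dispersion method we apply Cauchy's inequality for the second time with factors of *both* moduli inside. This covers bilinear forms up to the balanced case, and so allows prime factors up to $N^{1/3}$ in the modulus.

(b) We expand the resulting variance as a count of matrices of determinant $hN$. Both linear forms on the spectral side are then short, and Hölder's inequality gives the level $N^{5/8}$ without the Ramanujan conjecture. This use of Hölder's inequality comes from Blomer & Milićević [2]. Related counts appear in [10] and [21].

(c) The moduli we can handle suit Rosser's sieve with parameter $21/8$ in place of $2$. We recover much of the resulting loss by switching inside the iteration, in the spirit of Chen's double sieve ([5], [22]) and of Fouvry & Grupp [8].

The expected asymptotic formula is $D_{1,2}(N)\sim2\Theta(N)\log\log N$. We do not reach this order of magnitude, since our method does not break the parity barrier.

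We write $X\lesssim Y$ if $X\ll N^{\epsilon}Y$ for every $\epsilon>0$. All parameters are at most $N^{O(1)}$, $e(x):=e^{2\pi ix}$, and $\gamma$ is Euler's constant.

## § 2. The weights

Fix small $\delta,\varepsilon>0$ and put $I:=[\delta N,(1-\delta)N]$ and $N_*:=N^{1-\varepsilon}$. A *product set* is the multiset of products $p_1\cdots p_k\in I$ for which $(\log p_i/\log N)_{i\le k}$ lies in a fixed polytope in $[\eta_0,1]^k$, with $\eta_0>0$ fixed. Finite unions are allowed. For a product set $\mathcal B$ put
$$\mathcal A:=N-\mathcal B,\qquad \Pi(\mathcal B):=|\{n\in\mathcal A:n\text{ prime}\}|.$$
Let $\mathcal A_d$ consist of the multiples of $d$ in $\mathcal A$. Let $S(\mathcal A_d,z)$ count those divisible by no prime $p<z$ with $p\nmid N$.

**Lemma 2.1.** *Let $\mathcal B$ be the set of primes in $I$. Then*
$$D_{1,2}(N)\ge|\{n\in\mathcal A:\Omega(n)\le2\}|\ge\Upsilon_1-\tfrac12\Upsilon_2-\tfrac12\Upsilon_3-\Upsilon_4+O(N^{0.9}),\tag{2.1}$$
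*where*
$$\Upsilon_1:=S(\mathcal A,N_*^{1/9}),\qquad \Upsilon_2:=\sum_{N_*^{1/9}\le p<N_*^{1/3},\ p\nmid N}S(\mathcal A_p,N_*^{1/9}),$$
$$\Upsilon_3:=\Pi(\{p_1p_2p_3\in I:N_*^{1/9}\le p_1<N_*^{1/3}\le p_2<p_3\}),$$
$$\Upsilon_4:=\Pi(\{p_1p_2p_3\in I:N_*^{1/3}\le p_1<p_2<p_3\}).$$

*Proof.* All but $O(N^{0.9})$ of the $n$ counted by $\Upsilon_1$ are squarefree and prime to $N$. If such an $n$ has $k$ prime factors below $N_*^{1/3}$, its weight in $\Upsilon_1-\frac12\Upsilon_2$ is $1-k/2$. Suppose that this weight is positive and $\Omega(n)\ge3$. Then $\Omega(n)=3$, because $N_*^{10/9}>N$. So $n$ is counted by $\Upsilon_3$ if $k=1$, and by $\Upsilon_4$ if $k=0$. $\square$

## § 3. Matrices of large determinant

Let $q=q_1q_2$ be squarefree, and let $\mathfrak b$ be the cusp $1/q_2$ of $\Gamma_0(q)$, scaled by an Atkin–Lehner matrix. The Kloosterman sums of the pair $(\infty,\mathfrak b)$ are $S(m\overline{q_1},n;q_2c)$ with $(c,q_1)=1$, attached to the moduli $q_2c\sqrt{q_1}$ ([6], [15]).

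We write $\sum_f$ for the sum and integral over the part of the spectrum in Kuznetsov's formula ([6], Theorem 1) with spectral parameter or weight at most $T$, where $T\ge 1$. We use bases of Hecke eigenforms, with eigenvalues $\lambda_f(n)$. The Fourier coefficients are normalised so that the large sieve ([6], Theorem 2) reads
$$\sum_f\Big|\sum_{n\le L}b_n\rho_{f\mathfrak a}(\pm n)\Big|^2\lesssim T^2(1+L/q)\|b\|_2^2\qquad(\mathfrak a=\infty,\mathfrak b).\tag{3.1}$$

**Lemma 3.1.** *Let $(q,N)=1$, $H,M,L\ge1$, $H\ll N^{1/8}$, $q^2H\ll N$ and $|c_h|,|a_m|\le1$. Then*
$$\sum_f\Big|\sum_{\substack{h\le H\\(h,q)=1}}c_h\lambda_f(hN)\sum_{m\le M}a_m\rho_{f\infty}(\pm m)\sum_{n\le L}b_n\rho_{f\mathfrak b}(n)\Big|\lesssim T^2N^{1/4}H^{3/4}\sqrt{\frac{ML}q}\Big(\|b\|_\infty+\sqrt{\frac Mq}\|b\|_2\Big).$$

*Proof.* For holomorphic forms and Eisenstein series we have $\lambda_f(hN)\lesssim1$. By (3.1) they contribute $\lesssim T^2HM^{1/2}(1+ML/q)^{1/2}\|b\|_2$. This suffices, since $H^{1/4}\ll N^{1/4}q^{-1/2}$.

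Let $\sum^*$ run over Maass newforms of level dividing $q$, with spectral parameter at most $T$ and norm $1$ on $\Gamma_0(q)$. We recall two facts (see [2], § 5). First, $|\rho_{f\infty}(1)|^2=q^{-1}N^{o(1)}$. Secondly, the space spanned by the forms $f(\ell z)$ of level $q$ has an orthonormal basis whose members are combinations of the $f(\ell z)$ with coefficients $\lesssim1$. The Atkin–Lehner involutions act unitarily on this space. So at either cusp the $n$-th coefficient of a basis element is a combination of the numbers $\sqrt{\ell/q}\,\lambda_f(n/\ell)$, $\ell\mid q$, with coefficients $\lesssim1$.

We also have
$$\sum\nolimits^*\Big|\sum_{n\le L}b_n\lambda_f(n)\Big|^2\lesssim T^2(q+L)\|b\|_2^2,\tag{3.2}$$
$$\sum\nolimits^*|\lambda_f(n)|^2\lesssim T^2(q+n^{1/2}),\qquad\lambda_f(n)\lesssim n^{7/64}\qquad((n,q)=1).\tag{3.3}$$
These follow from (3.1), from Kuznetsov's formula with Weil's bound ([13], Chapter 16), and from [14].

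For newforms of a given level, the Hecke relations turn the product of two linear forms in $\lambda_f$, with coefficients $a,b$ and lengths $M,L$, into one of length $ML$. Its coefficients have norm
$$\lesssim\sum_t\|(a_{tm})_m\|_2\|(b_{tn})_n\|_2\lesssim\|a\|_2\|b\|_2.$$
Hence (3.2) gives, for $\ell,\ell'\mid q$,
$$\ell\ell'\sum\nolimits^*\Big|\sum_ma_{\ell'm}\lambda_f(m)\sum_nb_{\ell n}\lambda_f(n)\Big|^2\lesssim T^2ML\big(q\|b\|_\infty^2+M\|b\|_2^2\big).$$
By Cauchy's inequality it remains to show that
$$\sum\nolimits^*\Big|\sum_hc_h\lambda_f(hN)\Big|^2\lesssim T^2N^{1/2}H^{3/2}.\tag{3.4}$$

Since $\lambda_f(hN)=\sum_{t\mid(h,N)}\mu(t)\lambda_f(N/t)\lambda_f(h/t)$, we may replace the inner sum by $\lambda_f(N')P_f$. Here $N'\mid N$, and $P_f$ is a linear form of length at most $H$ with bounded coefficients. If $H\le N^\epsilon$, then (3.3) suffices. Otherwise $H\ll N^{1/8}$ provides a bounded integer $k$ with $N^{7/16}\le H^k\ll N^{9/16}$. Apply Hölder's inequality, (3.3), and (3.2) for $P_f^k$. As $q\ll N^{1/2}$, we get
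$$\sum\nolimits^*|\lambda_f(N')P_f|^2\lesssim T^2N^{\frac7{32k}}N^{\frac12(1-\frac1k)}H(N^{1/2}+H^k)^{1/k}\ll T^2N^{1/2}H\big(N^{\frac7{32k}}+HN^{-\frac9{32k}}\big).$$
Both terms in the last bracket are $\ll H^{1/2}$. This proves (3.4). $\square$

A *line of index $h$* is a pair $\mathfrak l=(v,u+\mathbb Zv)$ with $u,v\in\mathbb Z^2$ and $v_1u_2-v_2u_1=hN$.

Let $H,J,R,S\ge1$, $V_1,V_2\ge N^{1/4}$ and $0<\Delta\le\Delta_0\le1$. Put $U_i:=JV_i$ and $Y:=JV_1V_2$, and assume that
$$H\ll N^{1/8},\quad (RS)^4H\ll N,\quad NH\ll Y,\quad J\le RS/\Delta,\quad N^{3/8}\ll U_2/S\ll U_1/R.\tag{3.5}$$
We use the following weights.

- $\xi(r,s)$ is bounded and supported on squarefree $r\asymp R$, $s\asymp S$ prime to $N$. The prime factors of $r$ and of $s$ lie in two disjoint sets.
- $W$ is smooth and compactly supported in $(0,\infty)$, with $\int W=0$.
- $G$ is smooth, with values in $[0,1]$ and $k$-th derivatives $O_k(\Delta^{-k})$. It is supported in a square of side $O(\Delta_0)$ inside a fixed compact subset of $(0,\infty)^2$.

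For a line of index $h$ put
$$E(\mathfrak l):=\sum_{u\in\mathfrak l}W\Big(\frac{u_2}{U_2}\Big)\sum_{\substack{r\mid u_1,\ s\mid u_2\\(rs,h)=1}}\xi(r,s).$$

**Lemma 3.2.** *There is an absolute constant $C$ such that, summing over the lines of index $0<|h|\le H$,*
$$\sum_{\mathfrak l}G\Big(\frac{v_1}{V_1},\frac{v_2}{V_2}\Big)|E(\mathfrak l)|^2\lesssim\Delta_0^2HY+\Delta^{-C}JY\big\{RS(H/N)^{1/4}+N^{-1/32}\big\}.$$
*For a given support, the dependence on $W$ is through the square of a $C^k$-norm.*

*Proof.* Open the square, with the points $u$ and $u+jv$, where $j\ll J$.

1° *The terms $j=0$.* Given $h$ and $v$, there are $O(J\gcd(v_1,v_2))$ choices of $u$, and $\gcd(v_1,v_2)\mid hN$. So the terms with $u_1\ne0$ contribute $\lesssim HJ(\Delta_0^2V_1V_2+V_1+V_2)$. Those with $u_1=0$ have $v_1u_2=hN$ and contribute $\lesssim HV_2R^2\ll YHRN^{-3/8}$. Both bounds are acceptable, since (3.5) gives
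$$HRSN^{-3/8}\ll H^{3/4}N^{-1/8}\ll N^{-1/32}.\tag{3.6}$$

2° *Poisson summation.* Let $j\ne0$, and fix $r_1,s_1,r_2,s_2$ and $g:=(j,r_2s_2)$. The conditions are
$$r_1\mid u_1,\quad s_1\mid u_2,\quad r_2\mid u_1+jv_1,\quad s_2\mid u_2+jv_2.$$
The moduli are prime to $hN$, so there is no solution unless $(r_1s_1,r_2s_2)\mid g$. Put
$$r':=\frac{r_2}{(r_2,g)},\quad s':=\frac{s_2}{(s_2,g)},\quad r:=\frac{[r_1,r_2]}{r'},\quad s:=\frac{[s_1,s_2]}{s'},\quad q:=rr'ss'.$$
Then $q$ is squarefree, $(h,q)=1$, and
$$r's'\asymp RS/g,\qquad (RS)^2/g\ll q\ll(RS)^2,\qquad\sum_{r_1,s_1,r_2,s_2,g}1/q\lesssim1.\tag{3.7}$$
With $j\bar j\equiv1\pmod{r's'}$, the conditions become
$$u_1=rk,\qquad u_2=sc,\qquad v_2+\bar ju_2=s'y,\qquad r'\mid v_1+\bar ju_1.$$
Eliminating $v_1$ by the determinant equation leaves
$$rs'ky\equiv-hN\pmod{\mathfrak c},\qquad\mathfrak c:=r'sc,$$
which forces $(c,rs')=1$. In the variables $\alpha=u_1/U_1$, $\beta=v_2/V_2$, $\tau=u_2/U_2$, the weight is
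$$\Phi(\alpha,\beta):=G\big((hN/Y+\alpha\beta)/\tau,\beta\big)\,W(\tau)\,\overline{W(\tau+\beta j/J)}.$$
Poisson summation in $k$ and $y$ gives
$$\frac Y{rs'\mathfrak c^2}\sum_{m,n}\mathcal T(m,n)\,e\Big(-\frac{n\bar j}{r's'}\Big)\widehat\Phi\Big(\frac m{\tau M_0},\frac n{\tau L_0}\Big),\tag{3.8}$$
where $M_0:=rr'U_2/U_1\ll RS$ and $L_0:=Jr's'$. Note that $M_0L_0\ll Jq$. Here $\mathcal T(m,n)$ is the sum of $e((mk+ny)/\mathfrak c)$ over the solutions of the congruence. Sorting them by $t=(y,\mathfrak c)$, we find
$$\mathcal T(m,n)=\sum_{t\mid(m,hN,c)}t\,S\big(-\overline{rs'}\,mhN/t^2,\,n;\,\mathfrak c/t\big).\tag{3.9}$$

3° *The term $m=n=0$.* The number $\mathcal T(0,0)\lesssim\mathfrak c$ does not depend on $j$. As a function of $j$, $\widehat\Phi(0,0)$ has total variation $O(\Delta_0^2)$, and its integral is zero because $\int W=0$. By Möbius inversion, its sum over the $j\ne0$ with $(j,r_2s_2)=g$ is $\lesssim\Delta_0^2$. Summing over $c$ gives $\lesssim\Delta_0^2Y/q$. By (3.7) the total is $\lesssim\Delta_0^2HY$.

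From now on we suppress factors $\Delta^{-O(1)}$. We may restrict (3.8) to $m\lesssim M_0$ and $n\lesssim L_0$.

4° *The other terms with $mn=0$.* Now (3.9) consists of Ramanujan sums. So $\mathcal T(m,n)\lesssim(hN,c)(m+n,\mathfrak c)$, which is $\lesssim1$ on average. Summing over the frequencies and over $c\ll U_2/s$ gives
$$\lesssim\frac Yq\cdot\frac{M_0+L_0}{r'U_2}=\frac Yq\Big(\frac r{U_1}+\frac{Js'}{U_2}\Big)\lesssim\frac Yq\,RSN^{-3/8}.$$
By (3.6) and (3.7) the total is $\lesssim JYN^{-1/32}$.

5° *The terms with $mn\ne0$.* Fix the signs, and localise smoothly to $|m|\asymp M$, $|n|\asymp L$, $|h|\asymp H'$. We have
$$\frac{Yt}{rs'\mathfrak c^2}=\frac1\tau\sqrt{\frac Y{M_0L_0}}\cdot\frac1{(\mathfrak c/t)\sqrt{rs'}}.$$
For every $t$, the argument in Kuznetsov's formula with $q_1=rs'$, $q_2=r's$ is
$$z=\frac{4\pi\sqrt{|mnh|N}}{\mathfrak c\sqrt{rs'}}\asymp Z:=\sqrt{\frac{MLH'N}{M_0L_0Y}}\lesssim1.$$
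Express $\tau$ through $z,m,n,h$. The weight becomes a smooth compactly supported function of $z/Z$, $m/M$, $n/L$, $h/H'$, $j/J$, independent of $t$. We separate the last four variables by Fourier inversion and apply Kuznetsov's formula to the sum over $c/t$.

The Bessel transforms are $\lesssim Z^{-1/2}$, by Selberg's bound for exceptional eigenvalues. They decay rapidly beyond some $T\lesssim1$ ([6], Lemma 7.1; [1], Lemma 1). The sum over $t$ is evaluated by
$$\sum_{t\mid(m,hN)}\rho_{f\infty}(\pm|mh|N/t^2)=\lambda_f(|h|N)\,\rho_{f\infty}(\pm|m|).$$
We arrive at the sum of Lemma 3.1, with
$$|b_n|\le\Big|\sum_j\kappa_j\,e\Big(\pm\frac{n\bar j}{r's'}\Big)\Big|,\qquad|\kappa_j|\le1.$$
There are $O(J/g)$ values of $j$, and $\lesssim1$ of them lie in each class modulo $r's'$. Thus $\|b\|_\infty\ll J/g$. Completing the sum over $n$ gives $\|b\|_2^2\lesssim L_0J/g$. Hence
$$q^{-1/2}\big(\|b\|_\infty+\sqrt{M/q}\,\|b\|_2\big)\lesssim J/\sqrt{qg}\ll J/(RS).$$
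The contribution is therefore
$$\lesssim\sqrt{\frac{YML}{M_0L_0}}\;Z^{-1/2}N^{1/4}H'^{3/4}\frac J{RS}\lesssim\frac{JY^{3/4}H^{1/2}}{RS}.$$
There are $\lesssim(RS)^2$ choices of $r_1,s_1,r_2,s_2,g$. Since $Y\gg NH$, the total is $\lesssim JY\,RS(H/N)^{1/4}$. $\square$

## § 4. Application to the remainder terms

**Proposition 4.1.** *Fix $0<\eta\le1/32$. Let $N^{1/4}\le L\le M$ with $ML\in I$. Let $\alpha_m,\beta_n\lesssim1$ be supported on $[M,(1+\frac\delta{10})M]$ and $[L,(1+\frac\delta{10})L]$. For $0\le i\le3$ let $\xi_i(d_i)$ be bounded and supported on $d_i\asymp D_i$. On the supports, assume that $d_0d_1d_2d_3$ is always squarefree and prime to $N$, and that $d_1d_2d_3$ has no prime factor below $N^\eta$. Put $H_0:=L/D_0$ and suppose that*
$$N^\eta\le H_0\le N^{1/8},\qquad D_2D_3^2H_0^{1/4}\le N^{1/4-\eta}.$$
*Suppose also that* (i) $L^2D_1^2D_2\le N^{1-\eta}$, *or* (ii) $d_1=d_2=1$ *on the supports. Then, for some $\eta'>0$ and with $\xi:=\xi_1*\xi_2*\xi_3$,*
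$$\sum_{d_0}\xi_0(d_0)\sum_{mn\equiv N\,(d_0)}\alpha_m\beta_n\sum_k\xi(k)\Big(\mathbf 1_{k\mid N-mn}-\frac1k\Big)\ll N^{1-\eta'}.$$

*Proof.* Put $\Delta:=N^{-\eta/(C+3)}$ and $Y:=ML^2/D_0\asymp NH_0$. It suffices to prove the bound $\lesssim\Delta^{5/4}N$ when $n$ is confined to an interval of length $\Delta L$.

Take a smooth majorant $\psi(m/M)$ for the range of $m$, with $N-mn\asymp N$ on its support. By Cauchy's inequality in $m$ and $d_0$, it is enough to show that
$$\sum_{d_0}\sum_{n\equiv n'\,(d_0)}\beta_n\overline{\beta_{n'}}\sum_{k,k'}\xi(k)\overline{\xi(k')}\sum_{mn\equiv N\,(d_0)}\psi\Big(\frac mM\Big)\Big(\mathbf 1_{k\mid N-mn}-\frac1k\Big)\Big(\mathbf 1_{k'\mid N-mn'}-\frac1{k'}\Big)\lesssim\Delta^{5/2}Y.\tag{4.1}$$
Here $d_0$ runs over the support of $\xi_0$ and $(n,d_0)=1$. Multiply out the two brackets. We show that in each of the four resulting sums, the sum over $m$ can be replaced by $\pm M\widehat\psi(0)/(d_0kk')$ with total error $\lesssim\Delta^{5/2}Y$. These main terms cancel. Consider first the product of the two indicators.

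*Degenerate terms.* Call a term bad if $n=n'$, or if one of $(k,k')$, $(k,n)$, $(k',n')$, $(kk',n-n')$ exceeds $1$. The prime factors of $kk'$ are at least $N^\eta$, so the bad main terms total $\lesssim YN^{-\eta}$. The solutions with $n=n'$ number $\lesssim N$. In any other bad solution, a prime $p\mid kk'$ divides both $N-mn$ and $n-n'$. There are $\lesssim N$ choices of $m,n,d_0,p$, then $O(H_0/p)$ of $n'$, and then $\lesssim1$ of $k,k'$. So bad terms contribute $\lesssim YN^{-\eta}$, and we discard them.

*Passage to lines.* Write $k=ar$ and $k'=a's$, where $a=d_1d_2$, $r=d_3$, $a'=d_1'$, $s=d_2'd_3'$. Let $A,R,A',S$ be the sizes of these variables. Fix $\mathfrak o:=(d_0,n,n',a,a')$. The conditions $d_0a\mid N-mn$ and $d_0a'\mid N-mn'$ put $m$ in one class modulo $d_0aa'$. As $m$ runs through this class,
$$u:=\Big(\frac{N-mn}{d_0a},\frac{N-mn'}{d_0a'}\Big)$$
runs through a line with $v=(na',n'a)$ and index $h=(n-n')/d_0\ll\Delta H_0$. Put
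$$V_1:=LA',\qquad V_2:=LA,\qquad J:=M/(D_0AA'),$$
so that $JV_1V_2=Y$. There are $\lesssim\Delta^2V_1V_2$ tuples $\mathfrak o$, and each line comes from $\lesssim1$ of them.

The remaining conditions are $r\mid u_1$, $s\mid u_2$ and $(r,s)=(rs,h)=1$. They imply $(r,v_1)=(s,v_2)=1$, so they describe exactly the solutions that are not bad. The weight is $\psi(m/M)=\psi_{\mathfrak o}(u_2/JV_2)$, where $\psi_{\mathfrak o}$ has bounded derivatives and support in a fixed compact subset of $(0,\infty)$.

Let $K\ge0$ be the least integer with $2^KJ>RS/\Delta$. With $\psi_{\mathfrak o}^\flat(x):=\psi_{\mathfrak o}(x)-\frac12\psi_{\mathfrak o}(x/2)$ we have
$$\psi_{\mathfrak o}(x)=2^{-K}\psi_{\mathfrak o}(2^{-K}x)+\sum_{0\le i<K}2^{-i}\psi^\flat_{\mathfrak o}(2^{-i}x).$$
For given $r,s$, the variable $u_2$ runs through one class modulo $rsv_2$. By Poisson summation, the first function on the right yields $M\widehat\psi(0)/(d_0kk')$ with negligible error.

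*The remaining scales.* Since $\int\psi^\flat_{\mathfrak o}=0$, we can write $\psi^\flat_{\mathfrak o}=\Psi_{\mathfrak o}'$ with $\Psi_{\mathfrak o}$ compactly supported. For a fixed cutoff $W_0$,
$$\psi_{\mathfrak o}^\flat(x)=\int\widehat{\Psi_{\mathfrak o}}(\theta)\,\frac{d}{dx}\big(W_0(x)e(\theta x)\big)\,d\theta,$$
and $\widehat{\Psi_{\mathfrak o}}$ decays rapidly, uniformly in $\mathfrak o$. So we may replace $\psi^\flat_{\mathfrak o}$ by a function $W$ of integral zero that does not depend on $\mathfrak o$.

Next colour the primes red or blue at random (compare Fouvry [7]). Then $\mathbf 1_{(r,s)=1}$ is $2^{\Omega(rs)}=O(1)$ times the probability that all primes of $r$ are red and all primes of $s$ are blue. So we may assume that these primes lie in disjoint sets.

Apply Lemma 3.2 with $2^iJ$, $2^iY$ in place of $J$, $Y$, and with $H\asymp\Delta H_0$. Condition (3.5) holds because $RS=D_2D_3^2$ and
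$$JV_1/R=JV_2/S\asymp N/(D_0D_1D_2D_3)\gg N^{3/8}.$$
In case (i), take $\Delta_0=1$ and note that $J\gg N^\eta H_0$. In case (ii) we have $v=(n,n')$ and $J\gg H_0$, and we take $\Delta_0=\Delta$. In both cases the bound is $\lesssim4^i\Delta^3JY$. By Cauchy's inequality over $\mathfrak o$, each $i$ contributes
$$\lesssim2^{-i}(\Delta^2V_1V_2)^{1/2}(4^i\Delta^3JY)^{1/2}=\Delta^{5/2}Y.$$

For the term $k^{-1}\mathbf 1_{k'\mid N-mn'}$, take out the factor $\sum_k\xi(k)/k\lesssim1$ and repeat the argument with $a=r=1$. This increases $J$ and $JV_1/R$, decreases $RS$, and leaves $JV_2/S$ unchanged, so all the conditions still hold. The other cross term is its conjugate. The last term follows from Poisson summation, as $M/D_0\ge N^\eta$. $\square$

Call a tuple of positive numbers *admissible* if, for every $\nu\in[\frac13,\frac12]$, its entries can be divided into groups $0,1,2,3$, with sums $\tau_0,\dots,\tau_3$, so that
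$$x_0:=\nu-\tau_0\ge0,\quad x_1:=1-2\nu-2\tau_1-\tau_2\ge0,\quad x_2:=\tfrac14-\tfrac14x_0-\tau_2-2\tau_3\ge0.$$
Observe that
$$\tfrac58-(\tau_0+\tau_1+\tau_2+\tau_3)=\tfrac98x_0+\tfrac12x_1+\tfrac12x_2.\tag{4.2}$$

**Lemma 4.2.**

(i) *The empty tuple is admissible, and so is $(t)$ for $t\le\frac13$.*

(ii) *If $(t_1,\dots,t_{k-1})$ is admissible and $\frac58-t_1-\dots-t_k\ge\frac{13}8t_k$, then $(t_1,\dots,t_k)$ is admissible.*

(iii) *$(t_1,t_2)$ is admissible if $t_2\le t_1\le\frac15$.*

(iv) *$(t,t_1,t_2)$ is admissible if $t\le\frac13$ and $t_2\le t_1\le\min(\frac19,\frac14-\frac t2)$.*

*Proof.* (i) Use group 0.

(ii) The entry $t_k$ can join group 0 if $x_0\ge t_k$, group 1 if $x_1\ge2t_k$, group 2 if $x_1,x_2\ge t_k$, and group 3 if $x_2\ge2t_k$. If all four fail, then $x_0<t_k$ and $x_1+x_2<3t_k$. By (4.2) this gives $\frac58-t_1-\dots-t_{k-1}<\frac{21}8t_k$, contrary to the hypothesis.

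(iii) Put $t_1$ in group 0. If $t_2$ does not fit there as well, then $x_1>1-2t_1-2t_2\ge t_2$ and $x_2>\frac14(1-t_2)\ge t_2$. So $t_2$ fits in group 2.

(iv) Put $t$ in group 0. Then $x_0+\frac12x_1=\frac12-t\ge2t_1$, so $t_1$ fits in group 0 or 1. If afterwards $x_0<t_2$, then $x_2>\frac14(1-t_2)\ge2t_2$. So $t_2$ fits in group 0 or 3. $\square$

From now on, a prime $p_i$ in a modulus has exponent $t_i:=\log p_i/\log N_*$.

**Proposition 4.3.** *Let $\mathcal B$ be a product set and $\eta>0$. Let $\mathcal P$ be a fixed polytope of admissible tuples $t_1>\dots>t_k\ge\eta$. Let $\xi(b)$ be bounded and supported on squarefree $b\le N^{\varepsilon/6}$ whose prime factors are below $N_*^\eta$. Then, for every $A>0$,*
$$\sum_{\substack{d=bp_1\cdots p_k,\ (d,N)=1\\(t_1,\dots,t_k)\in\mathcal P}}\xi(b)\Big(|\mathcal A_d|-\frac{|\mathcal B|}{\varphi(d)}\Big)\ll\frac N{(\log N)^A}.$$

*Proof.* With negligible error we may replace $|\mathcal B|$ by the number of $l\in\mathcal B$ prime to $d$. Detect each prime factor of $l$ by $\Lambda/\log$, and apply Heath-Brown's identity [12] with Möbius variables at most $N^{1/3}$.

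Split all variables, including $b$ and the $p_i$, into intervals of relative length $(\log N)^{-B}$. Treat the factors $1/\log$ as constant on each box, and discard the boxes that meet a boundary of the region of summation. By Cauchy's inequality and the moments of the divisor function, this costs $O(N(\log N)^{O(1)-B/2})$. In each remaining box the variables are independent, and the $p_i$ lie in disjoint intervals.

If a factor of $l$ exceeds $l^{2/3}$, its coefficient is $1$ or $\log$. Summing over it first gives an error $\lesssim N^{1/3}$ for each $d\le N^{5/8}$, which is acceptable.

Otherwise we can group the factors into a convolution $\alpha*\beta$ with $L\le M$ and $L\asymp N^\nu$, $\nu\in[\frac13,\frac12]$. The sequence $\beta$ satisfies the Siegel–Walfisz condition. So by the Bombieri–Vinogradov theorem for convolutions ([3], Theorem 0), $\alpha*\beta$ has every level of distribution below $\frac12$, uniformly in the residue class. We may therefore assume that $d>N^{0.49}$.

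Choose groups for this $\nu$ and one point of the box. Let $d_i$ be the product of the primes in group $i$, with $b$ included in $d_0$. Recompute $x_0,x_1,x_2$ with $\tau_i=\log d_i/\log N$. Since $N_*=N^{1-\varepsilon}$, we find, up to $o(1)$, that
$$x_0\ge\varepsilon/6,\qquad x_2\ge\varepsilon/8,\qquad\text{and either }x_1\ge\varepsilon\eta\text{ or }d_1=d_2=1.$$
Also $x_0\le0.12$ by (4.2). So Proposition 4.1 lets us replace $\mathbf 1_{l\equiv N\,(d)}$ by $\mathbf 1_{l\equiv N\,(d_0)}/(d_1d_2d_3)$. As $d_0\ll N^{1/2-\varepsilon/6}$, the Bombieri–Vinogradov theorem replaces this by $\mathbf 1_{(l,d_0)=1}/(\varphi(d_0)d_1d_2d_3)$. Passing to $\mathbf 1_{(l,d)=1}/\varphi(d)$ costs $\lesssim N/N_*^{\eta}$. $\square$

## § 5. Rosser's sieve with switching

Put
$$\varpi(s):=\int_0^\infty\exp\Big(-sz-\int_0^z\frac{1-e^{-u}}u\,du\Big)dz.$$
Then $s\varpi'(s)=-\varpi(s+1)$ and $s\varpi(s)\to1$ as $s\to\infty$ ([9], Chapter 11). Define
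$$A_0:=\frac2{\varpi(\frac{13}8)+\frac5{13}\varpi(\frac{21}8)},\qquad A_1:=\frac2{\varpi(\frac{13}8)+\frac{10}{11}\int_{17/8}^{21/8}\varpi(s)\,ds},$$
and $B_0:=\frac5{13}A_0$, $B_1:=\frac5{11}A_1$. Numerically $\varpi(\frac{13}8)\approx0.40688$, $\varpi(\frac{21}8)\approx0.28556$, and the integral is $\approx0.15450$. Thus
$$3.870<A_0<3.871,\qquad3.6535<A_1<3.6545.$$

For $i=0,1$ we define $F_i,f_i$ as follows. On $(0,\frac{21}8]$ put
$$sF_i(s):=A_i,\qquad sf_0(s):=B_0\mathbf 1_{s=21/8},\qquad sf_1(s):=\tfrac{10}{11}A_1\max(s-\tfrac{17}8,0),$$
so that $sf_i(s)=B_i$ at $s=\frac{21}8$. For larger $s$ extend them continuously by
$$(sF_i(s))'=f_i(s-1),\qquad(sf_i(s))'=F_i(s-1).\tag{5.1}$$

**Lemma 5.1.** *We have $f_i(s)\le1\le F_i(s)$ for all $s>0$.*

*Proof.* We use Iwaniec's adjoint method. Put $P:=F_i+f_i$ and $Q:=F_i-f_i$. For $s\ge\frac{21}8$,
$$s(s-1)Q(s)-\int_{s-1}^suQ(u)\,du=0,\qquad s\varpi(s)P(s)+\int_{s-1}^s\varpi(u+1)P(u)\,du=2.$$
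Indeed, both left sides are constant by (5.1), and our choice of constants gives these values at $s=\frac{21}8$.

Since $Q>0$ initially, the first identity shows that $Q>0$ everywhere. Now $sF_i'(s)=f_i(s-1)-F_i(s)$ and $sf_i'(s)=F_i(s-1)-f_i(s)$, so $F_i$ continues to decrease and $f_i$ to increase. The first identity then gives $Q\to0$, and the second gives $P\to2$. $\square$

For $\sigma\ge\frac{17}8$ put
$$\tilde f_i(s):=\frac1s\Big(B_i+A_i\log\frac{8(s-1)}{13}\Big),\qquad K_i(\sigma):=\int_{\min(\sigma,21/8)}^{21/8}\{\tilde f_i(s)-f_i(s)\}\,ds.$$
The integrand is non-negative.

We now describe the iteration. Let $\mathcal B$ be a product set, let $\eta>0$ be small, and put
$$w:=N_*^\eta,\qquad\Xi:=2e^{-\gamma}C_N|\mathcal B|/\log N_*.$$
A *term* is a quantity $S(\mathcal A_d,N_*^t)$ with $d=p_1\cdots p_k$. Its parameters are $y:=\frac58-t_1-\dots-t_k$ and $s:=y/t$. To *expand* it is to apply Buchstab's identity
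$$S(\mathcal A_d,N_*^t)=S(\mathcal A_d,w)-\sum_{w\le p<N_*^t,\ p\nmid N}S(\mathcal A_{dp},p).$$
The terms in the last sum are its *children*. A term is *upper* or *lower* according to the bound we need for it, and these types alternate. We expand only terms with admissible tuples, so there are $O(1/\eta)$ generations.

To $S(\mathcal A_d,w)$ we apply the fundamental lemma ([9], Chapter 6) with level $N^{\varepsilon/6}$. Proposition 4.3 controls the remainders. By Mertens' formula, the sum of $S(\mathcal A_d,w)$ over a polytope $\mathcal P$ of admissible tuples is
$$\{1+O(e^{-\varepsilon/6\eta})\}\,\Xi\int_{\mathcal P}\frac1\eta\,\frac{dt_1\cdots dt_k}{t_1\cdots t_k}+o(\Theta(N)).$$
Over all generations the errors add up to $O(\eta^{-2}e^{-\varepsilon/6\eta}\Xi)+o(\Theta(N))$, which is negligible as $\eta\to0$. We express this by saying that $S(\mathcal A_d,w)$ has *density* $1/\eta$, and we state bounds for other terms in the same way.

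Equations (5.1) give
$$\frac{F_i(y/t)}t=\frac{F_i(y/\eta)}\eta-\int_\eta^tf_i\Big(\frac yu-1\Big)\frac{du}{u^2}\qquad(y/t>1),\tag{5.2}$$
$$\frac{f_i(y/t)}t=\frac{f_i(y/\eta)}\eta-\int_\eta^tF_i\Big(\frac yu-1\Big)\frac{du}{u^2}\qquad(y/t\ge\tfrac{21}8).\tag{5.3}$$
Identity (5.3) extends to $y/t\ge\frac{17}8$ in two ways:

- (A) with $\tilde f_i$ in place of $f_i$ on $[\frac{17}8,\frac{21}8]$;
- (B) for $i=1$, with the constant $\frac{10}{11}A_1$ in place of $F_1$ on $(0,\frac{13}8)$.

**Proposition 5.2.** *With $U:=3.327$, every product set $\mathcal B$ satisfies*
$$\Pi(\mathcal B)\le 2UC_N|\mathcal B|/\log N+o(\Theta(N)).$$

*Proof.* We have $\Pi(\mathcal B)\le S(\mathcal A,N_*^{1/5})$, an upper term with $s=\frac{25}8$. Replace each lower term with $s<\frac{21}8$ by $0$, and expand all other terms. Every expanded term has $s\ge\frac{13}8$, so its tuple is admissible by Lemma 4.2(ii). Induct from the last generation, using (5.2), (5.3) and Lemma 5.1. This shows that upper terms have density at most $F_0(s)/t$, and lower terms have density at least $f_0(s)/t$. For the initial term we get $\frac85A_0$.

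By Lemma 4.2(iii) we may also expand the children of the initial term with $\frac{17}8\le s<\frac{21}8$, and all their children, before returning to the rule above. By (A), these lower terms have density at least $\tilde f_0(s)/t_1$. Since $|dt_1|/t_1^2=ds/y$, where $y$ belongs to the parent, the bound improves to $\frac85\{A_0-K_0(\frac{17}8)\}$. Finally
$$\frac{K_0(17/8)}{A_0}=\int_{17/8}^{21/8}\Big(\frac5{13}+\log\frac{8(s-1)}{13}\Big)\frac{ds}s>0.0434,$$
and $\frac85e^{-\gamma}\times3.871\times0.9566<3.3266$. It remains to take $\varepsilon$, and then $\eta$, small. $\square$

When $\mathcal B$ consists of primes, Proposition 5.2 bounds the terms that we cannot expand. Put
$$F^*:=1+1.003(F_1-1),\qquad f^*:=1-1.003(1-f_1),\qquad\sigma(t):=\max\Big(\frac{37}8-9t,\ 1+\frac1{2-4t}\Big).$$

**Proposition 5.3.** *For $\mathcal B$ the set of primes in $I$,*
$$\Upsilon_1\ge\{9f^*(\tfrac{45}8)+o(1)\}\,\Xi,$$
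$$\Upsilon_2\le\Big\{\int_{1/9}^{1/3}\Big(9F^*(\tfrac{45}8-9t)-\frac{K_1(\sigma(t))}{5/8-t}\Big)\frac{dt}t+o(1)\Big\}\,\Xi.$$

*Proof.* Replace each lower term with $s<\frac{17}8$ by $0$. Stop at each upper term with $s<\frac{13}8$. Expand all other terms, as Lemma 4.2(i) and (ii) permit.

A stopped term $S(\mathcal A_d,p_k)$ has $t_k\le\frac19$ and $s\ge\frac98$. So $u:=\log(N/d)/\log p_k\ge\frac{27}8+\frac98>4$. Up to $O(1)$, the term counts the $n=dm\in I$ such that $m$ has no prime factor below $p_k$ and $N-n$ is prime. Without the last condition, the number of such $n$ is
$$\{\omega(u)+o(1)\}\frac{|I|}{d\log p_k},$$
where Buchstab's function satisfies $\omega(u)\le0.5616$ (see [22], § 5). As the tuple of $d$ runs over a polytope, these $n$ form a product set. By Proposition 5.2, the stopped terms have density at most $0.5616\,e^\gamma U/t_k$. Moreover
$$0.5616\,e^\gamma U<3.328<1+1.003\big(\tfrac{10}{11}A_1-1\big).$$

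The constant function $1$ satisfies (5.2) and (5.3). So these identities, with (A) and (B), are preserved by the map $x\mapsto1+1.003(x-1)$. Induction as before, using (B), shows that expanded upper terms have density at most $F^*(s)/t$, and that lower terms have density at least $f^*(s)/t$. This proves the first inequality, and the second without $K_1$.

Now let $p=N_*^t$ be the prime in $\Upsilon_2$. A child with $\sigma(t)\le s<\frac{21}8$ has $t_1\le\min(\frac19,\frac14-\frac t2)$, and $\sigma(t)\ge\frac{17}8$. By Lemma 4.2(iv), all its children may be expanded. So we can use (A) in place of (B), which raises our bound for its density by at least $\{\tilde f_1(s)-f_1(s)\}/t_1$. Integrating over $t_1$ gives the saving $K_1(\sigma(t))/(\frac58-t)$. $\square$

## § 6. Proof of Theorem

For the set of primes in $I$ we have $\Xi=\{2e^{-\gamma}+O(\delta+\varepsilon)\}\Theta(N)$. We estimate the four terms of (2.1), omitting errors $O((\delta+\varepsilon)\Theta(N))$.

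1° *Lower bound for $\Upsilon_1$.* Proposition 5.3 gives $\Upsilon_1\ge G_1\Theta(N)$, where
$$G_1:=18e^{-\gamma}(1-1.003\,I_1),\qquad I_1:=1-f_1(\tfrac{45}8).$$

2° *Upper bound for $\Upsilon_2$.* Proposition 5.3 also gives $\Upsilon_2\le G_2\Theta(N)$, where
$$G_2:=18e^{-\gamma}(\log3+1.003\,I_2)-2I_3,$$
$$I_2:=\int_1^3\{F_1(\tfrac{45}8-u)-1\}\frac{du}u,\qquad I_3:=e^{-\gamma}\int_{2/9}^{1/3}\frac{K_1(\sigma(t))}{t(5/8-t)}\,dt.$$

3° *Upper bounds for $\Upsilon_3$ and $\Upsilon_4$.* By the prime number theorem, the two product sets have $\{I_4+O(\delta+\varepsilon)\}N/\log N$ and $O(\varepsilon N/\log N)$ elements, where
$$I_4:=\int_{1/9}^{1/3}\frac{\log(2-3t)}{t(1-t)}\,dt.$$
By Proposition 5.2, $\Upsilon_3\le G_3\Theta(N)$ with $G_3:=2UI_4$, and $\Upsilon_4$ is absorbed in the error.

4° *Numerical computation.* We have $sF_1(s)=A_1$ for $s\le\frac{25}8$, and $f_1=\tilde f_1$ on $[\frac{21}8,\frac{33}8]$. Further values follow by integrating (5.1).

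| $s$ | 21/8 | 25/8 | 29/8 | 33/8 | 37/8 | 41/8 |
|---|---|---|---|---|---|---|
| $F_1(s)$ | 1.3920 | 1.1693 | 1.0547 | 1.0181 | 1.0053 | 1.0014 |
| $f_1(s)$ | 0.6327 | 0.8452 | 0.9416 | 0.9819 | 0.9948 | 0.9986 |

*Table 1. Rounded values of $F_1$ and $f_1$*

Numerical integration gives the following.

| | $I_1$ | $I_2$ | $I_3$ | $I_4$ |
|---|---|---|---|---|
| approximate value | 0.00035 | 0.0850 | 0.0121 | 0.4296 |
| bound used | $<0.0004$ | $<0.0851$ | $>0.0119$ | $<0.4297$ |

*Table 2. The quantities $I_1,\dots,I_4$*

Hence $G_1>10.1022$, $G_2<11.9418$ and $G_3<2.8593$, so that
$$G_1-\tfrac12G_2-\tfrac12G_3>2.701.$$
Taking $\delta$ and $\varepsilon$ small in (2.1), we obtain, for large $N$,
$$D_{1,2}(N)\ge|\{n\in\mathcal A:\Omega(n)\le2\}|\ge2.7\,\Theta(N).\tag{6.1}$$
This proves the Theorem. $\square$

5° *Proof of the Corollary.* The products $rq\in I$ of two primes with $q^{2/3}<r\le q$ form a product set. Its size is at most $\{\log\frac32+o(1)\}N/\log N$, because $\int_{2/5}^{1/2}\frac{dt}{t(1-t)}=\log\frac32$. By Proposition 5.2, these products contribute at most $\{2U\log\frac32+o(1)\}\Theta(N)<2.699\,\Theta(N)$ to (6.1). Every remaining $n$ gives a representation of the required form. $\square$
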